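# The height of random PATRICIA tries and digital search trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the height of the PATRICIA trie and of the digital search tree built from $n$ independent random strings. For every memoryless source we find the limit law of the height and show that it is concentrated on at most two explicit consecutive values. This settles Rényi's problem on the number of conclusive random queries needed to identify $n$ objects, and in the unbiased case it proves a prediction of Knessl and Szpankowski. We also prove two-point concentration for Markov sources with positive transition probabilities, tightness for a much wider class of sources, and two-point concentration of the fill-up level. The location of the height comes from a Mellin and saddle point analysis of functions of the form $\exp(-c\log^2 w)$.

*Keywords:* Rényi's problem, PATRICIA trie, digital search tree, two-point concentration, Mellin transform, saddle point method.

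## 1. Introduction

Let $\mathcal A$ be a finite alphabet with at least two letters. Let $X_1,X_2,\dots$ be independent infinite strings over $\mathcal A$ with a common law $\mu$, called the *source*. For a finite word $v$, we write $|v|$ for its length, $v^-$ for $v$ without its last letter, and $\mu(v)$ for the probability that $X_1$ begins with $v$. The source is *memoryless* if the letters of $X_1$ are independent and each equals $c\in\mathcal A$ with probability $p_c>0$. We consider two trees.

**Definition 1.1.**

- (PAT) A word $v$ is *branching* if, for at least two letters $c$, the word $vc$ is a prefix of one of $X_1,\dots,X_n$. The *depth* of $X_i$ is the number of its branching prefixes. The height $H_n$ of the *PATRICIA trie* is the largest depth.
- (DST) The strings $X_1,\dots,X_n$ are inserted in order, and each occupies its shortest unoccupied prefix. Thus $X_1$ occupies the empty word. The height $H_n$ of the *digital search tree* is the largest length of an occupied word.

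Both trees are standard data structures, and both heights have a second meaning. Rényi [15] asked how many random queries are needed to identify $n$ objects. In the version of Pittel and Rubin [14], each round splits every class of still indistinguishable objects by coin tosses, and inconclusive splits are discarded. The number of rounds is then the height of a PATRICIA trie. The height of the digital search tree is the length of the longest phrase in the Lempel–Ziv parsing.

Pittel [13] found the first order of both heights. For memoryless sources it is $\log_{1/p}n$, where $p=\max_c p_c$. Devroye [4] proved laws of large numbers for PATRICIA tries over general sources.

Most finer results concern the unbiased binary source. For the digital search tree, the work of Aldous and Shields [1], Knessl and Szpankowski [11] and Drmota [5] was followed by a proof of two-point concentration by Drmota, Fuchs, Hwang and Neininger [6]. See [9] for the related regular fragmentation process. For the PATRICIA trie, the second term $\sqrt{2\log_2n}$ is known from [14, 3]. Knessl and Szpankowski [12] predicted, by non-rigorous WKB methods, concentration on one or two points at $\log_2n+\sqrt{2\log_2n}-\frac12$. We know of no proof of this prediction.

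For a binary source with letter probabilities $p>q$, the best result known to us is due to Drmota, Magner and Szpankowski [7]. They showed that the PATRICIA trie satisfies, in probability,
$$H_n=\log_{1/p}n+\tfrac12\log_{p/q}\log n+o(\log\log n).$$
This leaves open the limit law, and even the boundedness of the fluctuations.

We determine the limit law of both heights for every memoryless source, see Theorem 3.1. In particular, for an explicit $\kappa_n$ and every $\delta>0$,
$$\mathbb P\big[\lfloor\kappa_n-\delta\rfloor\le H_n\le\lfloor\kappa_n+\delta\rfloor\big]\to1. \tag{1.1}$$
For the unbiased binary PATRICIA trie, $\kappa_n$ is the value predicted in [12]. For the biased one, put $a=\log(1/p)$, $b=\log(p/q)$ and $\ell=\log_{1/p}n$. Then
$$\kappa_n=\ell+\frac1{2b}\log\frac{2eb^2\ell}{a\log\ell}-\frac12-\frac{\log(1/q)}a .$$
For the digital search tree, $\log(1/q)$ is replaced by $\log\big((\log\ell)/(eb)\big)$.

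The longest Lempel–Ziv phrase is treated in Corollary 3.4. In Theorem 4.1 we prove tightness whenever the conditional letter probabilities stay away from $1$, and two-point concentration for Markov sources with positive probabilities. Theorem 5.1 locates the fill-up level on two points, where [7] had an error $o(\log\log\log n)$ in the biased case.

The analytic part follows the method that Robles and Zeindler [16] used for permutations with logarithmic cycle weights. A Mellin transform expresses the logarithm of a generating function through a polynomial $P$ in a logarithmic variable. A saddle point argument is then run with the slowly growing quantity $P'$ as its large parameter. We use this to evaluate the probability that one path of the tree is unusually long, see Theorem 2.4. Here $P$ is quadratic and appears with a negative sign.

The quadratic case goes back to de Bruijn [2], and estimates of the type (2.7) also appear in [8] and, for $p=1/2$, in [6]. Our main task is to reduce the whole tree to such one-path probabilities with relative error $o(1)$.

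## 2. Poisson model and asymptotic theorems

Section 2.1 collects properties shared by the two trees. Section 2.2 studies the functions that describe a single long path. We assume throughout that, for some $p<1$,
$$\mu(vc)\le p\,\mu(v)\quad\text{for all words }v\text{ and letters }c, \tag{2.1}$$
and we put $a=\log(1/p)$. Statements without the label PAT or DST hold for both trees. Implied constants may depend on the source.

### 2.1. The Poisson model

Let the strings arrive at the points of a Poisson process of rate one, and let $H(x)$ be the height at time $x$. For $m\ge1$, put
$$G_m(x)=\mathbb P[H(x)\ge m],\qquad c_m=\mathbb P[H_{m+1}=m].$$

**Lemma 2.1.** *For $x>0$ and $0\le\rho\le1$,*
$$e^{-x}\frac{c_mx^{m+1}}{(m+1)!}\le G_m(x)\le\frac{c_mx^{m+1}}{(m+1)!}, \tag{2.2}$$
$$G_m(\rho x)\ge\rho^{m+1}G_m(x). \tag{2.3}$$
*Furthermore, as $n\to\infty$,*
$$\sup_{k\ge1}\big|\mathbb P[H_n\ge k]-G_k(n)\big|\to0. \tag{2.4}$$

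*Proof.* Adding strings, at any place in the order, cannot decrease the height. For DST this holds because inserting a string preserves inclusion between sets of occupied words.

If the height is at least $m$, then some $m+1$ of the strings have height $m$ on their own. For PAT, take a deepest string and one string leaving it at each of $m$ branching prefixes. For DST, take the strings that occupy a path of length $m$ from the root.

The expected number of such subfamilies is the upper bound in (2.2). The lower bound is the probability that exactly $m+1$ strings arrive and have height $m$. If each string is kept with probability $\rho$, a given subfamily survives with probability $\rho^{m+1}$. This gives (2.3).

By monotonicity,
$$G_k(n-n^{2/3})-o(1)\le\mathbb P[H_n\ge k]\le G_k(n+n^{2/3})+o(1).$$
Thus (2.3) implies (2.4) for $k\le n^{1/4}$. Height at least $k$ forces two strings to share a prefix of length $k-1$. So for larger $k$ both probabilities are at most $n^2p^{k-1}=o(1)$. ∎

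Let $\mathcal S$ be a set of words, none of which is a prefix of another. The strings beginning with the words $v\in\mathcal S$ form independent Poisson processes of rates $\mu(v)$. Hence the PATRICIA tries below these words are independent.

For DST we use the first passage description from [1]. Once $v^-$ is occupied, the word $v$ becomes occupied at rate $\mu(v)$. The occupation times can therefore be written as
$$T_v=\sum_{z\text{ prefix of }v}\frac{E_z}{\mu(z)}, \tag{2.5}$$
where the $E_z$ are independent standard exponential variables and the sum includes $z=v$. Given the times $T_{v^-}$ for $v\in\mathcal S$, the subtrees at these words are independent. At time $x$, the subtree at $v$ is a digital search tree for the conditional source, observed at time $(x-T_{v^-})_+\,\mu(v)$.

### 2.2. Asymptotic theorems for a single path

For $0\le m\le\infty$ and $\varepsilon>0$, define
$$\Psi_m(\varepsilon)=\begin{cases}\displaystyle\varepsilon\prod_{i=1}^m\Big(1-e^{-(1-p)\varepsilon p^{-i}}\Big)&\text{(PAT)},\\[3mm] \displaystyle\mathbb P\Big[\sum_{i=0}^mp^iE_i\le\varepsilon\Big]&\text{(DST)},\end{cases}$$
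with independent standard exponential variables $E_i$. We write $\Psi=\Psi_\infty$.

**Lemma 2.2.**

1. *For $m<\infty$, the value $\Psi_m(xp^m)$ lies between $e^{-x}$ and $1$ times*
$$x^{m+1}p^{m(m+1)/2}(1-p)^m\quad\text{(PAT)},\qquad \frac{x^{m+1}p^{m(m+1)/2}}{(m+1)!}\quad\text{(DST)}.$$
2. *If $d$ is an integer with $0\le d\le m\le\infty$, and if $\varepsilon\le p^d$ and $0<\rho\le1$, then $\Psi_m(\rho\varepsilon)\le e\rho^d\Psi_m(\varepsilon)$.*
3. *If $m\ge1$ and $x/m\to\infty$, then $\Psi(xp^m)\sim\Psi_m(xp^m)$.*

*Proof.* (1) For PAT, use $ye^{-y}\le1-e^{-y}\le y$. For DST, integrate the density of $(p^iE_i)_{i\le m}$ over the simplex. Its exponential factor lies in $[e^{-x},1]$ there.

(2) For $m=d$ this follows from (1). For PAT, the remaining factors increase with $\varepsilon$. For DST, condition on $Y=\sum_{d<i\le m}p^iE_i$ and use $\rho\varepsilon-Y\le\rho(\varepsilon-Y)$.

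(3) This is immediate for PAT. For DST, rescaling the simplex gives $\Psi_m(\rho\varepsilon)\ge\rho^{m+1}\Psi_m(\varepsilon)$. With $Y=\sum_{i>m}p^{i-m}E_i$ we get
$$1\ge\frac{\Psi(xp^m)}{\Psi_m(xp^m)}\ge\mathbb E\big[(1-Y/x)_+^{m+1}\big]\ge1-\frac{m+1}{(1-p)x}.\qquad∎$$

The behaviour of $\Psi$ near $0$ is governed by the two sums
$$f(w)=-\sum_{i\ge1}\log\big(1-e^{-wp^{-i}}\big),\qquad g(w)=\sum_{i\ge0}\log(1+wp^i).$$

**Lemma 2.3.** *Let $P(r)=r^2/(2a)+r/2$. As $r\to\infty$, we have $f(e^{-r})=P(-r)+O(1)$. Moreover, with $w=e^r$,*
$$g(w)=P(r)+O(1),\qquad wg'(w)=P'(r)+O(1),\qquad -w^2g''(w)=P'(r)+O(1).$$

*Proof.* Termwise integration, as in [10], gives the Mellin transforms
$$f^*(s)=\frac{\Gamma(s)\zeta(s+1)}{e^{as}-1}\quad(\operatorname{Re}s>0),\qquad g^*(s)=\frac{\pi}{s\sin(\pi s)\,(1-e^{as})}\quad(-1<\operatorname{Re}s<0).$$
Away from their poles, both decay exponentially in vertical strips. In the inversion formulas we move the line of integration to $\operatorname{Re}s=-1/2$ and $\operatorname{Re}s=1/2$, respectively.

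Near $0$, both $\Gamma(s)\zeta(s+1)$ and $\pi/(s\sin\pi s)$ equal $s^{-2}+O(1)$, and $(e^{as}-1)^{-1}=(as)^{-1}-\frac12+O(s)$. The triple pole at $0$ therefore contributes $P(-r)$ and $P(r)$, respectively, plus constants. The simple poles $2\pi ij/a$ with $j\ne0$ and the shifted integral contribute functions of $r$ that are bounded, together with their first two derivatives. ∎

**Theorem 2.4.** *As $u\to\infty$,*
$$\log\Psi(p^u)=-\frac{au^2}2-u\lambda(u)+O(\log^2u),\qquad \lambda(u)=\begin{cases}a/2-\log(1-p)&\text{(PAT)},\\ a/2+\log u-1&\text{(DST)}.\end{cases} \tag{2.6}$$
*More precisely, for DST let $w$ solve the saddle point equation $g'(w)=\varepsilon$, and put $\sigma=\varepsilon w$. Then*
$$\Psi(\varepsilon)\sim\frac{\exp(\sigma-g(w))}{\sqrt{2\pi\sigma}}\qquad(\varepsilon\to0). \tag{2.7}$$

*Proof.* For PAT we have $\log\Psi(\varepsilon)=\log\varepsilon-f((1-p)\varepsilon)$, so Lemma 2.3 gives (2.6).

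For DST, the series $\sum p^iE_i$ has Laplace transform $e^{-g}$. Since $g'$ decreases to $0$, the saddle point is unique and tends to infinity. Put $\alpha_j=wp^j/(1+wp^j)$. By Lemma 2.3,
$$\sum_j\alpha_j=\sigma\to\infty,\qquad\sum_j\alpha_j^2=\sigma+O(1).$$
Laplace inversion along the line $w(1+iy)$ gives
$$\Psi(\varepsilon)=\frac{e^{\sigma-g(w)}}{2\pi}\int_{-\infty}^\infty\frac{e^{i\sigma y}}{1+iy}\prod_{j\ge0}\frac1{1+i\alpha_jy}\,dy .$$
Substitute $y=z/\sqrt\sigma$. For fixed $z$, Taylor expansion shows that the integrand tends to $e^{-z^2/2}$. Since $1+\alpha_j^2y^2\ge(1+y^2)^{\alpha_j^2}$, its modulus for large $\sigma$ is at most
$$(1+z^2/\sigma)^{-\sigma/4}\le(1+z^2/4)^{-1}.$$
Dominated convergence proves (2.7).

Now let $\varepsilon=p^u$ and $w=e^r$. Then $r=au+\log\sigma$, and the saddle point equation reads $\sigma=P'(r)+O(1)$. Hence
$$\sigma=u+O(\log u),\qquad r=au+\log u+O(u^{-1}\log u).$$
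Inserting these values and $g(w)=P(r)+O(1)$ into (2.7) gives (2.6). ∎

## 3. Limit law of the height

### 3.1. Assumptions and main theorem

In this section the source is memoryless, $p=\max_cp_c$ and $\ell=\log_{1/p}n$. We call $c$ *maximal* if $p_c=p$, and we let $\nu$ be the number of maximal letters. Put
$$K=\frac12\prod_{i\ge1}\frac{\sum_cp_c^i(1-p_c)}{\nu p^i(1-p)\big(1-\sum_cp_c^{i+1}\big)}\quad\text{(PAT)},\qquad K=\prod_{i\ge1}\frac{\sum_cp_c^i}{\nu p^i}\quad\text{(DST)}.$$
The factors tend to $1$ geometrically, so $0<K<\infty$. If $\nu\ge2$, we define
$$U=\sqrt{\frac{2\ell\log\nu}a},\qquad\kappa_n=\ell+U+\frac{\log\nu-\lambda(U)}a .$$
If $\nu=1$, let $q$ be the second largest letter probability and $\nu'$ its multiplicity. With $b=\log(p/q)$, we then define
$$U=\frac{\log\ell}b,\qquad\kappa_n=\ell+\frac1{2b}\log\frac{2e\nu'b\ell}{aU}-\frac{\lambda(U)}a .$$

**Theorem 3.1.** *Let $\Lambda_k(n)=K\sum_{|w|=k}\Psi(n\mu(w))$. Uniformly for integers $k=\kappa_n+O(1)$,*
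$$\mathbb P[H_n<k]=\exp(-\Lambda_k(n))+o(1), \tag{3.1}$$
$$\log\Lambda_k(n)=-aU(k-\kappa_n)+O(\log^2U). \tag{3.2}$$
*In particular, (1.1) holds, even with $\delta=U^{-1/2}$.*

*Remark.* One value does not suffice for all $n$. By (2.3) and (2.4), for large $k$ the probability $\mathbb P[H_n\ge k]$ increases from $0$ to $1$ in steps of size $o(1)$ as $n$ grows. It is therefore close to $1/2$ for some $n$.

The proof uses two lemmas. The first gives the upper tail of the height of a small tree.

**Lemma 3.2.** *Fix $C\ge1$. As $u\to\infty$, uniformly for integers $m\in[u,Cu]$,*
$$G_m(p^{u-m})\sim K\nu^m\Psi_m(p^u).$$

For the second, let $\mathcal S$ be the set of words $v$ with $n\mu(v)\le\log^3n<n\mu(v^-)$. For large $n$, every infinite string has exactly one prefix in $\mathcal S$. Each $v\in\mathcal S$ satisfies $|v|\le\ell$ and $n\mu(v)\asymp\log^3n$. In particular, $\mathcal S$ has at most $n$ elements, and these have at most $n$ proper prefixes altogether.

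**Lemma 3.3.** *For $k=\kappa_n+O(1)$, the estimate (3.2) holds, and*
$$K\sum_{v\in\mathcal S}\nu^{k-|v|}\,\Psi\big(n\mu(v)p^{k-|v|}\big)\sim\Lambda_k(n). \tag{3.3}$$

The lemmas are proved in Sections 3.2 and 3.3. We first deduce the theorem.

*Proof of Theorem 3.1.* By (2.4) we may work with $H(n)$. For $v\in\mathcal S$, put $x_v=n\mu(v)$ and $m_v=k-|v|$, and define $u_v$ by $p^{u_v}=x_vp^{m_v}$. Then
$$u_v\ge k-\ell\gg\log\log n,\qquad 0\le m_v-u_v\ll\log\log n,\qquad x_v/m_v\to\infty .$$
Lemmas 3.2 and 2.2(3) give, uniformly in $v$,
$$G_{m_v}(x_v)\sim K\nu^{m_v}\Psi(p^{u_v}).$$
These numbers tend to $0$ uniformly by (2.6). Their sum is $(1+o(1))\Lambda_k(n)$ by (3.3).

For PAT, with probability $1-o(1)$ every $v\in\mathcal S$ is a prefix of some string. All proper prefixes of words in $\mathcal S$ are then branching. In this case $H(n)<k$ holds exactly when, for every $v$, the trie below $v$ has height less than $m_v$.

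For DST, with probability $1-o(1)$ we have $E_z\le2\log n$ for all proper prefixes $z$ of words in $\mathcal S$. By (2.5) and (2.1), this implies
$$T_{v^-}\le\frac{2\log n}{(1-p)\mu(v^-)}\ll\frac n{\log^2n}\qquad(v\in\mathcal S).$$
Given these times, the subtrees reach level $k$ independently. Since $m_v\ll\log n$, (2.3) shows that they do so with probabilities $(1+o(1))G_{m_v}(x_v)$.

In both cases we obtain
$$\mathbb P[H(n)<k]=\exp\big(-(1+o(1))\Lambda_k(n)\big)+o(1),$$
which is (3.1). Let $\delta=U^{-1/2}$. By (3.2), $\Lambda_k(n)\to\infty$ for $k=\lfloor\kappa_n-\delta\rfloor$ and $\Lambda_k(n)\to0$ for $k=\lfloor\kappa_n+\delta\rfloor+1$. This proves (1.1). ∎

### 3.2. Proof of Lemma 3.2

Put $\Phi_j(x)=\nu^j\Psi_j(xp^j)$. Let $r_j$ and $R_j$ be the infimum and the supremum of $G_j(x)/\Phi_j(x)$ over $0<x\le p^{u-j}$. They are finite by (2.2) and Lemma 2.2(1). We show that both equal $K+o(1)$ for $j_0\le j\le m$, where $j_0=\lfloor u/2\rfloor$.

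We begin with $j=j_0$. In a digital search tree, $j+1$ strings have height $j$ exactly when, at each level, all strings still to be placed choose the same letter. In a PATRICIA trie, each group of $i+1\ge3$ strings must split into groups of sizes $i$ and $1$ at its first branching word. Hence
$$c_j=\prod_{i=1}^j\sum_cp_c^i\quad\text{(DST)},\qquad c_j=\frac{(j+1)!}2\prod_{i=1}^j\frac{\sum_cp_c^i(1-p_c)}{1-\sum_cp_c^{i+1}}\quad\text{(PAT)}.$$
For $j=j_0$ we have $x\le p^{u/2}\to0$. So (2.2) and Lemma 2.2(1) give $r_{j_0},R_{j_0}\to K$.

To pass from $j-1$ to $j$, define the positive operators
$$A_cF(x)=\big(1-e^{-(1-p_c)x}\big)F(p_cx),\qquad BF(x)=\sum_ce^{-(1-p_c)x}F(p_cx)\qquad\text{(PAT)},$$
$$A_cF(x)=\int_0^xe^{-(x-y)}F(p_cy)\,dy,\qquad B=0\qquad\text{(DST)}.$$
For PAT we distinguish whether the empty word is branching. For DST we condition on the first arrival time. A union bound over the subtrees of the root gives
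$$G_j\le\sum_cA_cG_{j-1}+BG_j .$$

For a maximal letter $c$, the definitions give $\nu A_c\Phi_{j-1}=\Phi_j$. Let $d=\lfloor u/3\rfloor$, and choose $\beta<1$ with $\beta\ge p$ and $\beta\ge p_c/p$ for all non-maximal $c$. For $j>j_0$, $x\le p^{u-j}$ and non-maximal $c$, Lemma 2.2(2) yields
$$A_c\Phi_{j-1}(x)\ll\beta^d\Phi_j(x),\qquad B\Phi_j(x)\ll\beta^d\Phi_j(x).$$
Therefore
$$R_j\le\big(1+O(\beta^d)\big)R_{j-1}+O(\beta^d)R_j .$$
There are at most $Cu$ steps, so $R_j\le K+o(1)$ for $j_0\le j\le m$.

For the lower bound we keep only the $\nu$ subtrees that belong to maximal letters. Two given ones both have height at least $j-1$ with probability $G_{j-1}(py)^2$. Here $y=x$ for PAT, while for DST we condition on the time $y\le x$ that remains after the first arrival. Bonferroni's inequality gives, for maximal $c$,
$$G_j(x)\ge\Big(1-O\Big(\frac{G_{j-1}(px)}{\min(1,x)}\Big)\Big)\,\nu A_cG_{j-1}(x).$$

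Put $\varepsilon=xp^j$, so that $\varepsilon\le\min(x,p^u)$. Lemma 2.2(2), applied at the point $p^d$ with $\rho=\varepsilon p^{-d}$, gives
$$\Psi_{j-1}(\varepsilon)\le e(\varepsilon p^{-d})^d\ll\varepsilon\,p^{u^2/5}.$$
By the upper bound already proved,
$$\frac{G_{j-1}(px)}{\min(1,x)}\ll\nu^{Cu}p^{u^2/5}=o(1/u).$$
Thus $r_j\ge(1-o(1/u))r_{j-1}$, and $r_m\ge K-o(1)$. ∎

### 3.3. Proof of Lemma 3.3

Put $\psi=k-\ell$, so that $np^k=p^\psi$. The left side of (3.3) is the part of $\Lambda_k(n)$ coming from those words $w$ whose letters after their prefix in $\mathcal S$ are all maximal.

*The case $\nu\ge2$.* Here $\psi=U+O(\log U)$. The words consisting only of maximal letters contribute $K\nu^k\Psi(p^\psi)$. By Lemma 2.2(2), the other words contribute at most
$$eK\Big(\Big(\sum_c(p_c/p)^{\lfloor\psi\rfloor}\Big)^k-\nu^k\Big)\Psi(p^\psi).$$
This is $o(\nu^k\Psi(p^\psi))$, because $k\beta^\psi\to0$. So (3.3) holds. Since $\ell\log\nu=aU^2/2$, Theorem 2.4 gives
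$$\log\Lambda_k(n)=-aU(\psi-U)+U\big(\log\nu-\lambda(U)\big)+O(\log^2U),$$
which is (3.2).

*The case $\nu=1$.* Here $\psi=U/2+O(\log U)$. Let $S_j$ be the sum of $\Psi(n\mu(w))$ over the words of length $k$ with exactly $j$ non-maximal letters, and put $u_j=\psi+jb/a$. We claim that
$$S_j\asymp\binom kj\nu'^{\,j}\,\Psi(p^{u_j}). \tag{3.4}$$
The lower bound comes from the words whose non-maximal letters all have probability $q$. The upper bound follows from Lemma 2.2(2), because $u_j\gg j$ implies
$$\Big(\sum_{c:\,p_c<p}(p_c/q)^{\lfloor u_j\rfloor}\Big)^j\ll\nu'^{\,j}.$$

We have $\log k\ll U$. Hence (3.4) and (2.6) give $S_j\le e^{-j}$ for $j>U^2$ and large $n$. For the remaining $j$, put
$$j_*=\frac{aU}{2b},\qquad D=\frac1b\log\frac{e\nu'\ell}{j_*},\qquad Q(u)=aD(u-\psi)-\frac{au^2}2-u\lambda(U).$$
Then $D=U+O(\log U)$ and $\kappa_n=\ell+D/2-\lambda(U)/a$. For $j\le U^2$, Stirling's formula, (3.4) and (2.6) give
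$$\log S_j=Q(u_j)+j\log\frac{j_*}j+u_j\big(\lambda(U)-\lambda(u_j)\big)+O(\log^2U). \tag{3.5}$$

The quadratic $Q$ is maximal at $\bar u=D-\lambda(U)/a=U+O(\log U)$. We have $Q(u)=Q(\bar u)-a(u-\bar u)^2/2$ and
$$Q(\bar u)=-aD(k-\kappa_n)+\frac{\lambda(U)^2}{2a}=-aU(k-\kappa_n)+O(\log^2U).$$

Note that $j-j_*=(a/b)(u_j-\bar u)+O(\log U)$. By the inequality $y\log(z/y)\le z-y$, the two middle terms of (3.5) are bounded above by $O(|u_j-\bar u|+\log U)$. When $|u_j-\bar u|\le b/a$, they are $O(\log U)$ in absolute value. It follows that
$$\max_{j\le U^2}\log S_j=Q(\bar u)+O(\log^2U).$$
This proves (3.2), and it shows that the terms with $j>U^2$ are negligible.

A word with $j\le U^2$ satisfies $n\mu(w)\ge e^{-O(U^2)}$. Its prefix in $\mathcal S$ therefore has length $k-O(U^2)$. All rearrangements of $w$ have the same probability. Only a proportion $O(U^4/k)=o(1)$ of them have a non-maximal letter in the last $O(U^2)$ places. This proves (3.3). ∎

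### 3.4. The longest Lempel–Ziv phrase

The Lempel–Ziv algorithm cuts a text into phrases. Each phrase is the shortest nonempty word that has not yet occurred as a phrase. Let $L_N$ be the length of the longest complete phrase in a text of $N$ letters from a memoryless source, and let $h=-\sum_cp_c\log p_c$.

**Corollary 3.4.** *Let $n=\lfloor hN/\log N\rfloor$. For every $\delta>0$,*
$$\mathbb P\big[\lfloor\kappa_n-\delta\rfloor\le L_N\le\lfloor\kappa_n+\delta\rfloor\big]\to1,$$
*where $\kappa_n$ is the value for DST.*

*Proof.* Since the letters are independent, the phrases have the same joint law as the words occupied by $X_2,X_3,\dots$. The number of phrases is almost surely $(1+o(1))hN/\log N$, see [17, Section II.2]. The height is monotone in $n$, and $\kappa_{n'}=\kappa_n+o(1)$ whenever $n'\sim n$. The claim follows from (1.1). ∎

## 4. Sources with memory

We now assume only (2.1). We do not give an explicit location in this generality, but the concentration remains.

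**Theorem 4.1.** *Let $h_n$ be a median of $H_n$.*

1. *The sequence $H_n-h_n$ is tight.*
2. *If the source is a Markov chain with positive initial and transition probabilities, then there are integers $k_n$ with $\mathbb P[H_n\in\{k_n,k_n+1\}]\to1$.*

Put $\varepsilon_k=n\max_{|w|=k}\mu(w)$. The theorem rests on the following lemma, which is proved in Section 4.1.

**Lemma 4.2.** *If $k=k(n)$ satisfies $\varepsilon_k\to0$, then $\min\big(\mathbb P[H_n<k],\,\mathbb P[H_n>k]\big)\to0$.*

*Proof of Theorem 4.1.* Put $\chi(y)=(1-e^{-y})\Psi(y)/y$ for PAT and $\chi(y)=\Psi(y)$ for DST. This function is positive and increasing, and it tends to $1$ at infinity. For every word $w$ with $x\mu(w)\ge y$,
$$\mathbb P[H(x)\ge|w|]\ge\chi(y). \tag{4.1}$$
For DST this follows from (2.5) and (2.1). For PAT, we require one string beginning with $w$ and one string leaving $w$ at each proper prefix.

Let $\ell_n$ be the least $k$ with $\varepsilon_k\le1$. By (2.1), $\varepsilon_{\ell_n+s}\le p^s$ and $\varepsilon_{\ell_n-1-s}\ge p^{-s}$ for $s\ge0$. So (4.1) and (2.4) show that $(\ell_n-H_n)_+$ is tight. In particular, $h_n\ge\ell_n-O(1)$.

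By passing to subsequences, we need only consider two cases.

If $h_n-\ell_n$ is bounded, we apply Lemma 4.2 with $k=h_n+s_n$, where $s_n\to\infty$ is arbitrary. This gives $\mathbb P[H_n>h_n+s_n]\to0$, and hence tightness.

If $h_n-\ell_n\to\infty$, the lemma with $k=h_n\pm1$ gives $\mathbb P[|H_n-h_n|>1]\to0$. With $k=h_n$, it shows that the smaller of the two probabilities $\mathbb P[H_n=h_n\pm1]$ tends to $0$. So two values suffice in this case, and (1) is proved.

For (2), it remains to show that $h_n-\ell_n\to\infty$. Let $\varrho$ be the smallest initial or transition probability. Fix $s$ and $R$, and put $k=\ell_n+s$. Some word $w$ of length $k$ has $n\mu(w)\ge\varrho^{s+1}$. Changing its $i$th letter, for $i=1,\dots,R$, gives words $w_i$ with
$$n\mu(w_i)\ge y:=\varrho^{s+3}.$$
Their prefixes of length $R$ are distinct.

With probability $1-o(1)$, all words of length less than $R$ are branching (PAT), or are occupied by time $n/2$ (DST). Applying (4.1) in the $R$ independent subtrees gives
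$$\mathbb P[H(n)<\ell_n+s]\le(1-\chi(y/2))^R+o(1).$$
Since $R$ and $s$ are arbitrary, $h_n-\ell_n\to\infty$. ∎

### 4.1. Proof of Lemma 4.2

Put $M(m)=\sqrt m$ for PAT and $M(m)=m^2$ for DST. We first show that there are numbers $\eta_m\to0$, depending only on $p$, such that every source with (2.1) satisfies
$$G_{m+1}(x)\le\eta_mG_m(x)\qquad(x\le M(m)). \tag{4.2}$$

For PAT, suppose that $m+2$ strings have height $m+1$. The two deepest share a prefix of length at least $m$. Removing one of them leaves a family of height $m$, in which the other is one of exactly two deepest strings. Hence $c_{m+1}\le2(m+2)p^mc_m$, and (2.2) gives
$$G_{m+1}(x)\le2xe^xp^m\,G_m(x).$$

For DST, let $N$ be the number of words $w$ of length $m$ with $T_w\le x$. By (2.5), $G_{m+1}(x)\le xp^m\,\mathbb EN$. Fix $w$, and let $z$ be its prefix of length $m-d$. If $w'$ has length $m$ and separates from $w$ at $z$, then $T_{w'}-T_z$ is independent of $T_w$. Requiring each of its $d$ summands to be at most $x$, we get
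$$\sum_{w'}\mathbb P[T_{w'}-T_z\le x]\le x^d\prod_{i=0}^{d-1}p^{m-d+i}\le\vartheta^d,\qquad\vartheta=xp^{(m-1)/2}.$$
For large $m$, this gives $\mathbb EN^2\le\mathbb EN/(1-\vartheta)$. By Cauchy–Schwarz, $G_m(x)\ge(1-\vartheta)\mathbb EN$. This proves (4.2).

We now fix a large $m_0$. For large $n$, every word $v$ of length $k-m_0$ satisfies $n\mu(v)\le|\mathcal A|^{m_0}\varepsilon_k\le1$. Let $\mathcal S'$ be the set of words, minimal in the prefix order, with $n\mu(v)\le M(k-|v|)$. Every infinite string has exactly one prefix $v\in\mathcal S'$, and $m_v:=k-|v|\ge m_0$.

Let $I_v$ indicate that the subtree at $v$, taken on its own, has height at least $m_v$. For DST this means that $T_w-T_{v^-}\le n$ for some extension $w$ of $v$ of length $k$. The $I_v$ are independent. Put $\Lambda=\sum_v\mathbb EI_v$ and $\eta=\sup_{m\ge m_0}\eta_m$. Applying (4.2) to the conditional sources, we obtain
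$$\mathbb P[H(n)>k]\le\eta\Lambda. \tag{4.3}$$

Let $I_v'\le I_v$ indicate that the full tree reaches depth $k$ below $v$. We claim that $\mathbb EI'_v\ge(1-\eta')\mathbb EI_v$, where $\eta'\to0$ as $m_0\to\infty$.

For PAT, it suffices that some string leaves $v$ at each proper prefix. This is independent of $I_v$, and it fails with probability at most $\sum_{i>m_0}e^{-(1-p)\sqrt i}$.

For DST, we have $\mathbb ET_{v^-}\le n/\big((1-p)(m_v+1)^2\big)$. So (2.3) gives
$$\mathbb EI'_v\ge\mathbb E\big[(1-T_{v^-}/n)_+^{m_v+1}\big]\,\mathbb EI_v\ge\Big(1-\frac1{(1-p)m_0}\Big)\mathbb EI_v .$$

If $H(n)<k$, then $\sum I_v\le\Lambda/2$ or $\sum(I_v-I'_v)\ge\Lambda/2$. The inequalities of Chebyshev and Markov yield
$$\mathbb P[H(n)<k]\le4/\Lambda+2\eta'. \tag{4.4}$$
The smaller of the bounds (4.3) and (4.4) is at most $2\sqrt\eta+2\eta'$. We conclude by using (2.4) and letting $m_0\to\infty$. ∎

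## 5. Fill-up level

Let the source be memoryless again. We write $F_n$ for the smallest depth of a string (PAT), or for the smallest length of an unoccupied word (DST). In Rényi's problem, $F_n$ is the round in which the first object is identified.

Let $\varrho=\min_cp_c$ have multiplicity $\nu_*$. If the letter probabilities are not all equal, let $\varrho'$ be the next smallest value. Put
$$\varphi_n=\log_{1/\varrho}\frac n{y_n},\qquad y_n=\begin{cases}\log\nu_*\cdot\log_{1/\varrho}n&\text{if }\nu_*\ge2,\\[1mm] \displaystyle\Big(\max_{j\in\mathbb N}\,j(\varrho/\varrho')^j\Big)\log\log n&\text{if }\nu_*=1.\end{cases}$$

**Theorem 5.1.** *For every $\delta>0$,*
$$\mathbb P\big[\lceil\varphi_n-\delta\rceil\le F_n\le\lceil\varphi_n+\delta\rceil\big]\to1.$$

*Remark.* For the unbiased binary digital search tree, two-point concentration of the fill-up level was proved in [6].

*Proof.* Put $Z_k(x)=\sum_{|w|=k}e^{-x\mu(w)}$. Suppose that $k=\varphi_n+O(1)$ and that $y=x\varrho^k\asymp y_n$. We claim that, for fixed $\tau>0$,
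$$Z_k(x)\to0\ \text{ if }y\ge(1+\tau)y_n,\qquad Z_k(x)\to\infty\ \text{ if }y\le(1-\tau)y_n. \tag{5.1}$$
There are at most $\nu_*^k(|\mathcal A|k)^j$ words with $j$ letters of probability greater than $\varrho$. Each of them has $x\mu(w)\ge y(\varrho'/\varrho)^j$.

If $\nu_*\ge2$, it follows that $Z_k(x)\sim\nu_*^ke^{-y}$, which gives (5.1). If $\nu_*=1$, then
$$j\log(|\mathcal A|k)\le(1+o(1))\,y_n(\varrho'/\varrho)^j$$
uniformly in $j$, which gives the first claim. For the second, take the $j$ that attains the maximum in $y_n$ and use $Z_k(x)\ge\binom kj\exp\big(-y(\varrho'/\varrho)^j\big)$.

We now prove the upper bound on $F_n$. Let $k=\lceil\varphi_n+\delta\rceil$ and $t_\pm=n\pm n^{2/3}$. For each word $w$ of length $k$, consider the following event.

- For PAT, exactly one string with prefix $w$ arrives by time $t_+$, and it arrives before $t_-$.
- For DST, $E_w>t_+\mu(w)$.

These events are independent. Each has probability at least $e^{-t_+\mu(w)}$, since $t_-\mu(w)\ge1$. By (5.1), one of them occurs with probability $1-o(1)$. The $n$th string arrives in $[t_-,t_+]$ with probability $1-o(1)$, and then $F_n\le k$.

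For the lower bound, let $N_k(x)$ be the expected number, at time $x$, of strings of depth at most $k$ (PAT), or of unoccupied words of length $k$ (DST). We show that, for fixed $\vartheta\in(0,1)$ and uniformly in $k$ and $x$,
$$N_k(x)\ll Z_k(\vartheta x). \tag{5.2}$$

For DST, this follows from (2.5) and Chernoff's bound
$$\mathbb P[T_w>x]\le e^{-\vartheta x\mu(w)}\prod_{i\ge0}(1-\vartheta p^i)^{-1}.$$

For PAT, we have $N_0(x)=xe^{-x}$ and $N_k(x)\le x$. For $k\ge1$, splitting at the root gives
$$N_k(x)\le\sum_cN_{k-1}(p_cx)+\sum_ce^{-(1-p_c)x}N_k(p_cx).$$
On the other hand, with $\gamma=(1-\vartheta)(1-p)$,
$$\sum_cZ_{k-1}(\vartheta p_cx)=Z_k(\vartheta x),\qquad e^{-(1-p_c)x}Z_k(\vartheta p_cx)\le e^{-\gamma x}Z_k(\vartheta x).$$
The bound (5.2) is clear for $k=0$ and for $x\le1$. Extending it from $x\le X$ to $x\le X/p$ multiplies the constant by at most $1+|\mathcal A|e^{-\gamma X}$. The product of these factors over $X=p^{-i}$ converges, which proves (5.2).

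Adding strings can only decrease the probability that a given word is unoccupied, or that a given string has depth at most $k$. A Poisson variable of mean $n-1$ is at most $n-1$ with probability at least $1/2$. A first moment bound therefore gives
$$\mathbb P[F_n\le k]\le4N_k(n-1)\ll Z_k\big(\vartheta(n-1)\big).$$
Take $k=\lceil\varphi_n-\delta\rceil-1$ and $\vartheta\in(\varrho^\delta,1)$. By (5.1), the right side tends to $0$. ∎

## References

[1] D. Aldous and P. Shields. A diffusion limit for a class of randomly-growing binary trees. *Probab. Theory Related Fields*, 79:509–542, 1988.

[2] N. G. de Bruijn. On Mahler's partition problem. *Indag. Math.*, 10:210–220, 1948.

[3] L. Devroye. A note on the probabilistic analysis of Patricia trees. *Random Structures Algorithms*, 3:203–214, 1992.

[4] L. Devroye. Universal asymptotics for random tries and PATRICIA trees. *Algorithmica*, 42:11–29, 2005.

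[5] M. Drmota. The variance of the height of digital search trees. *Acta Inform.*, 38:261–276, 2002.

[6] M. Drmota, M. Fuchs, H.-K. Hwang, and R. Neininger. Node profiles of symmetric digital search trees: concentration properties. *Random Structures Algorithms*, 58:430–467, 2021.

[7] M. Drmota, A. Magner, and W. Szpankowski. Asymmetric Rényi problem. *Combin. Probab. Comput.*, 28:542–573, 2019.

[8] T. Dunker, M. A. Lifshits, and W. Linde. Small deviation probabilities of sums of independent random variables. In *High Dimensional Probability*, Progr. Probab. 43, pages 59–74. Birkhäuser, 1998.

[9] P. Dyszewski, N. Gantert, S. G. G. Johnston, J. Prochno, and D. Schmid. Sharp concentration for the largest and smallest fragment in a $k$-regular self-similar fragmentation. *Ann. Probab.*, 50:1173–1203, 2022.

[10] P. Flajolet, X. Gourdon, and P. Dumas. Mellin transforms and asymptotics: harmonic sums. *Theoret. Comput. Sci.*, 144:3–58, 1995.

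[11] C. Knessl and W. Szpankowski. Asymptotic behavior of the height in a digital search tree and the longest phrase of the Lempel–Ziv scheme. *SIAM J. Comput.*, 30:923–964, 2000.

[12] C. Knessl and W. Szpankowski. Limit laws for the height in PATRICIA tries. *J. Algorithms*, 44:63–97, 2002.

[13] B. Pittel. Asymptotical growth of a class of random trees. *Ann. Probab.*, 13:414–427, 1985.

[14] B. Pittel and H. Rubin. How many random questions are necessary to identify $n$ distinct objects? *J. Combin. Theory Ser. A*, 55:292–312, 1990.

[15] A. Rényi. On random subsets of a finite set. *Mathematica (Cluj)*, 3:355–362, 1961.

[16] N. Robles and D. Zeindler. Random permutations with logarithmic cycle weights. arXiv:1806.04700, 2018.

[17] P. C. Shields. *The Ergodic Theory of Discrete Sample Paths*. Graduate Studies in Mathematics 13. American Mathematical Society, 1996.
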